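\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Non-variational eigenvalues of the $p$-Laplacian]{Non-variational eigenvalues of the $p$-Laplacian bifurcating from a critical orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the eigenvalues of the Dirichlet $p$-Laplacian which appear when the symmetry of a ball is broken. For every $p\neq2$ and every dimension $N\geq2$ we obtain smooth strictly convex domains having an eigenvalue strictly between the second and the third Ljusternik--Schnirelmann eigenvalue. Thus the Ljusternik--Schnirelmann sequence exhausts the spectrum of all domains only in the linear case. If $p$ lies outside an explicit discrete set, the number of such eigenvalues can be made arbitrarily large.
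\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to decide for which exponents the minimax method finds all the eigenvalues of the $p$-Laplacian. Let $1<p<\infty$ and let $\Omega\subset\bR^N$ be a bounded domain. A number $\lambda$ is an eigenvalue if the problem
\begin{equation}\label{eq:main}
\left\{\begin{array}{rcll}
-\diver(|\nabla u|^{p-2}\nabla u)&=&\lambda|u|^{p-2}u&\text{ in }\Omega,\\
u&=&0&\text{ on }\partial\Omega
\end{array}\right.
\end{equation}
has a nonzero weak solution. The eigenvalues are the critical values of an even functional, so the Ljusternik--Schnirelmann theory gives a sequence $\lambda_1(\Omega)<\lambda_2(\Omega)\leq\lambda_3(\Omega)\leq\ldots$ of them. We call these eigenvalues variational. If $p=2$ or $N=1$, there are no others. It is also known that $\lambda_1(\Omega)$ and $\lambda_2(\Omega)$ are always the two smallest eigenvalues, see \cite{AnaTso}, \cite{CFG}. Whether all the eigenvalues are variational for $p\neq2$ and $N\geq2$ is an old problem of nonlinear analysis, see for instance \cite{Lindqvist}.

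Non-variational eigenvalues were first found for modifications of \eqref{eq:main}. Binding and Rynne \cite{BinRyn} obtained them for periodic and Neumann problems with a potential, see also the paper of Dr\'abek and Tak\'a\v{c} \cite{DraTak}. There are also examples on graphs \cite{Amghibech}, and on disconnected sets for equations whose two sides have different homogeneities \cite{BraFra}. For the problem \eqref{eq:main} itself, the closest result known to us is in a recent preprint of Bobkov \cite{Bobkov}. It gives a non-variational eigenvalue when $p>2$ is sufficiently close to $2$ and $\Omega$ is a planar rectangle close to a square. Its proof is a perturbation of the linear case.

We keep $p$ fixed and perturb the symmetry of the domain instead. The second eigenfunctions of a ball are not isolated, because they fill orbits of the group $O(N)$. Following Go\l\c{e}biewska and Stefaniak \cite{GolSte}, we consider whole critical orbits. They view a neighbourhood of an orbit as a twisted product of the group and a slice, its topological index being carried by the slice. The degree used in \cite{GolSte} requires a Hilbert space, and the index is computed there for non-degenerate orbits. Neither assumption is available for \eqref{eq:main}. Our first goal is to find a homological criterion for eigenvalues, see Lemma \ref{lem:index}. It implies that, after a deformation of the ball, every separated local minimum of the first variation along the orbits produces an eigenvalue, see Theorem \ref{thm:split}. For non-degenerate critical manifolds this principle is classical, see \cite{ACE}. A circle of eigenfunctions is perturbed in a similar spirit in \cite{BinRyn} and \cite{DraTak}.

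The second goal is to show that the first variation can have several such minima. It is determined by the function $|\nabla u|^p$ on the sphere. We prove that this function is axially symmetric for every second eigenfunction $u$, which gives the twisted product structure, see Theorem \ref{thm:axis}. For $p=2$ it is a quadratic polynomial. For $p\neq2$ we show, by studying it at a boundary point of the nodal set, that for some $u$ it contains a spherical harmonic of degree at least four, see Proposition \ref{prop:degree}.

These facts lead to the main result, Theorem \ref{thm:main}. \emph{For every $p\neq2$ and every $N\geq2$ there are smooth strictly convex domains $\Omega\subset\bR^N$, arbitrarily close to a ball, with an eigenvalue in the open interval $(\lambda_2(\Omega),\lambda_3(\Omega))$. If $p^2/(p-1)$ is not of the form $12j^2/(2j+1)$ with $j\in\mathbb{N}$, this interval can contain arbitrarily many eigenvalues.} These eigenvalues are missed by the other minimax sequences in common use as well, see Remark \ref{rem:other}.

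We do not decide whether the ball itself has a non-variational eigenvalue, nor whether the spectrum of a fixed domain is always discrete.

\section{Preliminaries}

From now on $1<p<\infty$, $p'=p/(p-1)$, $N\geq2$, and $\Omega\subset\bR^N$ is a bounded domain with smooth boundary. Elements of $W^{1,p}_0(\Omega)$ are extended by zero, and $u^{\pm}=\max\{\pm u,0\}$. We write $B$ for the open unit ball and $S$ for its boundary.

\subsection{Variational eigenvalues}
Put
\[
E(u)=\int|\nabla u|^p\,dx,\qquad R(u)=\frac{E(u)}{\|u\|_p^p},\qquad \cM(\Omega)=\{u\in W^{1,p}_0(\Omega)\colon\|u\|_p=1\}.
\]
The genus $\gen A$ of a compact symmetric set $A\subset\cM(\Omega)$ is the least $k$ for which there is an odd continuous map $A\to\bR^k\setminus\{0\}$. The variational eigenvalues are
\[
\lambda_k(\Omega)=\inf_{\gen A\geq k}\ \max_{u\in A}E(u).
\]
The functional $E$ satisfies the Palais--Smale condition on $\cM(\Omega)$. The first three statements below can be found in \cite{Le} and \cite{PAO}; (2) and (3) are consequences of the deformation lemma. For the last one see \cite{BelKaw}.

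\begin{Fact}\label{fact:var}\
\begin{enumerate}
\item Each $\lambda_k(\Omega)$ is an eigenvalue, and every eigenfunction corresponding to $\lambda_2(\Omega)$ changes sign.
\item If $\mu$ is not an eigenvalue, then for all small $\delta>0$ there is a deformation of $\cM(\Omega)$, along which $E$ does not increase, taking $\{E\leq\mu+\delta\}$ into $\{E\leq\mu-\delta\}$.
\item If $\gen A\geq k$ and $\max_AE=\lambda_k(\Omega)$, then $A$ contains an eigenfunction corresponding to $\lambda_k(\Omega)$.
\item If $u_0,u_1\in\cM(\Omega)$ are nonnegative, then $((1-s)u_0^p+su_1^p)^{1/p}$, $s\in[0,1]$, is a path in $\cM(\Omega)$ on which $E\leq\max\{E(u_0),E(u_1)\}$.
\end{enumerate}
\end{Fact}

\begin{Remark}\label{rem:other}
Dr\'abek and Robinson \cite{DraRob} and Perera \cite{Perera} defined minimax sequences using, respectively, odd images of spheres and the cohomological index. Their $k$-th terms are at least $\lambda_k(\Omega)$, with equality for $k=1,2$. Hence neither sequence meets the interval $(\lambda_2(\Omega),\lambda_3(\Omega))$.
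\end{Remark}

\subsection{Second eigenfunctions of the ball}
Put $\lambda_*=\lambda_2(B)$ and let $\cK\subset\cM(B)$ be the set of normalised eigenfunctions corresponding to $\lambda_*$. It is invariant under $O(N)$ and under the change of sign.

We use the standard regularity theory. Eigenfunctions are bounded in terms of the eigenvalue and the $L^p$-norm, see \cite{Le}. Bounded solutions with bounded right-hand side satisfy local $C^{1,\gamma}$-estimates up to a smooth part of the boundary on which they vanish, see \cite{Lieberman}. In particular $\cK$ is compact in $C^1(\overline B)$. By the Schauder theory, $u\in\cK$ is of class $C^2$ near every point of $\overline B$ at which $\nabla u\neq0$. For the Hopf lemma for the $p$-Laplacian we refer to \cite{Vazquez}.

For $u\in\cK$ define the functions $g_u,f_u\colon S\to\bR$ by
\[
g_u=-\frac{\partial u}{\partial\nu},\qquad f_u=|g_u|^p.
\]
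We call $f_u$ the flux of $u$. The following form of the Pucci--Serrin identity, valid for $C^1$-solutions, is due to Degiovanni, Musesti and Squassina \cite{DMS}.

\begin{Fact}\label{fact:Poh}
If $u\in\cK$ and $X$ is a smooth vector field on $\overline B$, then
\begin{multline*}
\int_B\Big((|\nabla u|^p-\lambda_*|u|^p)\diver X-p|\nabla u|^{p-2}\langle DX\,\nabla u,\nabla u\rangle\Big)dx\\
=-(p-1)\int_Sf_u(x)\langle X(x),x\rangle\,dS.
\end{multline*}
\end{Fact}

Taking $X(x)=x$ and constant fields, we get
\begin{equation}\label{eq:moments}
\int_Sf_u\,dS=p'\lambda_*,\qquad\int_Sf_u(x)\,x\,dS=0.
\end{equation}

Bobkov and Kolonitskii \cite{BobKol} proved that the nodal set of a second eigenfunction in a Steiner symmetric domain reaches the boundary. We need this only for the ball.

\begin{Fact}\label{fact:Payne}
If $u\in\cK$, then the closure of $\{x\in B\colon u(x)=0\}$ meets $S$. In particular $g_u$ has a zero.
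\end{Fact}

We will also use a property of $p$-harmonic functions of two variables, see \cite{Manfredi}.

\begin{Fact}\label{fact:plane}
The critical points of a nonconstant $p$-harmonic function on $\bR^2$ are isolated, and the function is real analytic outside of them.
\end{Fact}

\subsection{Rearrangements}
Let $H$ be an open half-space with $0\in\partial H$ and let $\sigma$ be the reflection in $\partial H$. The polarisation $u^H$ of $u$ equals $\max\{u,u\circ\sigma\}$ on $H$ and $\min\{u,u\circ\sigma\}$ outside $H$.

For $e\in S$ and $u\geq0$, the cap symmetrisation $u^e$ is the function which, on every sphere $|x|=r$, is equimeasurable with $u$ and is a nondecreasing function of $\langle x,e\rangle$. For the following properties see \cite{BWW}, \cite{SmeWil}.

\begin{Fact}\label{fact:rearr}
Let $u\in W^{1,p}_0(B)$.
\begin{enumerate}
\item $u^H\in W^{1,p}_0(B)$, $\|(u^H)^{\pm}\|_p=\|u^{\pm}\|_p$ and $E((u^H)^{\pm})=E(u^{\pm})$.
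\item If $u\geq0$, then $u^e\in W^{1,p}_0(B)$, $\|u^e\|_p=\|u\|_p$ and $E(u^e)\leq E(u)$.
\end{enumerate}
\end{Fact}

\section{Splitting of a critical orbit}

In this section we describe the eigenvalues which emanate from $\cK$ when the ball is deformed. We do not assume that $\cK$ is a single orbit, that it is isolated, or that it is non-degenerate.

\subsection{The nodal functional}
For a sign-changing $u\in W^{1,p}(\bR^N)$ put
\[
\Lambda(u)=\max\{R(u^+),R(u^-)\},\qquad P(u)=\frac{u^+}{\|u^+\|_p}-\frac{u^-}{\|u^-\|_p}\in L^p(\bR^N).
\]
Both maps are continuous, $\Lambda$ is even and $P$ is odd. They do not change when $u^+$ and $u^-$ are multiplied by positive constants. Since $R(u)$ is a convex combination of $R(u^+)$ and $R(u^-)$, we have $R\leq\Lambda$. Let
\[
\cN_t(\Omega)=\{u\in\cM(\Omega)\colon u^+\neq0,\ u^-\neq0,\ \Lambda(u)<t\}.
\]
The first lemma is a known characterisation of the second eigenvalue, compare \cite{CFG}, \cite{BobKol}.

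\begin{Lemma}\label{lem:min}
If $w\in W^{1,p}_0(\Omega)$ changes sign, then $\Lambda(w)\geq\lambda_2(\Omega)$. In the case of equality, $P(w)=P(u)$ for an eigenfunction $u\in\cM(\Omega)$ corresponding to $\lambda_2(\Omega)$. Every such eigenfunction satisfies $R(u^{\pm})=\lambda_2(\Omega)$.
\end{Lemma}

\begin{proof}
The circle $\cM(\Omega)\cap\operatorname{span}\{w^+,w^-\}$ has genus $2$, and $E\leq\Lambda(w)$ on it. This gives the inequality. In the case of equality, by Fact \ref{fact:var}(3), the circle contains a second eigenfunction $u=aw^+-bw^-$. It changes sign, so we may take $a,b>0$. The last claim follows by testing the equation with $u^{\pm}$.
\end{proof}

The next lemma plays the role of the nontriviality of the index. It shows that each separated part of a sublevel set of $\Lambda$ carries its own critical value.

\begin{Lemma}\label{lem:index}
Suppose that $\cN_c(\Omega)$ is the union of pairwise disjoint open sets $G_1,-G_1,\ldots,G_m,-G_m$. Then
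\begin{enumerate}
\item $\lambda_3(\Omega)\geq c$,
\item if $G_i\neq\emptyset$, then $\inf_{G_i}\Lambda$ is an eigenvalue.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $\cM_t=\{u\in\cM(\Omega)\colon E(u)<t\}$ and $\cN_t=\cN_t(\Omega)$.

To prove (1), put $h^{\pm}(u)=\max\{c\|u^{\pm}\|_p^p-E(u^{\pm}),0\}$. On $\cM_c$ we have $h^++h^->0$, and $h^+h^->0$ exactly on $\cN_c$. Let $\chi$ be equal to $1$ on the sets $G_i$, to $-1$ on the sets $-G_i$, and to $0$ elsewhere. Then
\[
(h^+-h^-,\ \chi h^+h^-)\colon\cM_c\to\bR^2\setminus\{0\}
\]
is continuous and odd. Hence compact symmetric subsets of $\cM_c$ have genus at most $2$, which gives (1).

We pass to (2). The sets
\[
\cM_t^{\pm}=\{u\in\cM_t\colon E(u^{\pm})<t\|u^{\pm}\|_p^p\}
\]
form an open cover of $\cM_t$, and their intersection is $\cN_t$. They are path connected. Indeed, let $u\in\cM_t^+$ and $u_s=u^+-su^-$ for $s\in[0,1]$. The number $E(u_s)-t\|u_s\|_p^p$ is an affine function of $s^p$ and is negative for $s=0,1$. So $u_s/\|u_s\|_p$ joins $u$ in $\cM_t^+$ to a nonnegative function. Any two nonnegative elements of $\cM_t^+$ are joined by Fact \ref{fact:var}(4). Finally, $\cM_t^-=-\cM_t^+$.

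It follows that the image of the Mayer--Vietoris homomorphism
\[
\partial_t\colon H_1(\cM_t)\to H_0(\cN_t)
\]
in singular homology contains $[w]-[-w]$ for every $w\in\cN_t$.

Suppose that $\mu=\inf_{G_i}\Lambda$ is not an eigenvalue. Since $\mu<c$, Fact \ref{fact:var}(2) gives $t\in(\mu,c)$ such that the inclusion induces a surjection $H_1(\cM_\mu)\to H_1(\cM_t)$. Choose $w\in G_i\cap\cN_t$. By the naturality of the Mayer--Vietoris sequence, $[w]-[-w]$ lies in the image of $H_0(\cN_\mu)\to H_0(\cN_t)$. However, the path component of $w$ in $\cN_t$ is contained in $G_i$, so it contains neither $-w$ nor a point of $\cN_\mu$. This is a contradiction.
\end{proof}

\subsection{Variation of the domain}
Fix $V\in C^{\infty}(S)$. For small $\eps>0$ and $u\in\cK$ define
\begin{equation}\label{eq:domain}
\Omega_\eps=\{rx\colon x\in S,\ 0\leq r<1+\eps V(x)\},\qquad F_V(u)=-(p-1)\int_SVf_u\,dS.
\end{equation}
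Call a smooth compactly supported vector field $X$ on $\bR^N$ adapted to $V$ if $X(x)=V(x)x$ on $S$. For such a field and small $\eps$, the diffeomorphism $\Phi_\eps=\mathrm{Id}+\eps X$ maps $B$ onto $\Omega_\eps$. A change of variables gives, uniformly in $v\in W^{1,p}_0(B)\setminus\{0\}$,
\begin{equation}\label{eq:expansion}
R(v\circ\Phi_\eps^{-1})=R(v)+\eps D_X(v)+O(\eps^2R(v)),
\end{equation}
where
\[
D_X(v)=\frac1{\|v\|_p^p}\int_B\Big((|\nabla v|^p-R(v)|v|^p)\diver X-p|\nabla v|^{p-2}\langle DX\,\nabla v,\nabla v\rangle\Big)dx.
\]
This expression is linear in $X$. In the variable $v$ it is continuous and homogeneous of degree zero.

\begin{Lemma}\label{lem:field}
The map $P$ is injective on $\cK$. Moreover, for every $u\in\cK$ there is a field $X$ adapted to $V$ such that $D_X(u^+)=D_X(u^-)=F_V(u)$.
\end{Lemma}

\begin{proof}
Fix $u\in\cK$. Choose a point of $\{u>0\}$ which is closer to $\{x\in B\colon u(x)=0\}$ than to $S$, and take the largest ball around it contained in $\{u>0\}$. By the Hopf lemma, there is $z\in B$ on the boundary of this ball with $u(z)=0$ and $\nabla u(z)\neq0$.

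If $\tilde u\in\cK$ and $P(\tilde u)=P(u)$, then $\tilde u=au^+-bu^-$ with $a,b>0$. The differentiability of $\tilde u$ at $z$ forces $a=b$, so $\tilde u=u$.

By Fact \ref{fact:Poh}, every adapted field satisfies
\begin{equation}\label{eq:average}
\|u^+\|_p^pD_X(u^+)+\|u^-\|_p^pD_X(u^-)=F_V(u).
\end{equation}
Near $z$ the function $u$ is of class $C^2$ and $\{u=0\}$ is a hypersurface. Let $Z$ be a field supported near $z$. On $\{u>0\}$ the integrand of $D_Z(u^+)$ is the divergence of
\[
(|\nabla u|^p-\lambda_*u^p)Z-p|\nabla u|^{p-2}\langle Z,\nabla u\rangle\nabla u.
\]
Therefore
\[
\|u^+\|_p^pD_Z(u^+)=(p-1)\int_{\{u=0\}}|\nabla u|^{p-1}\langle Z,\nabla u\rangle\,dS,
\]
which is nonzero for a suitable $Z$. Adding a multiple of $Z$ to an adapted field, we obtain an adapted field $X$ with $D_X(u^+)=F_V(u)$. Then $D_X(u^-)=F_V(u)$ by \eqref{eq:average}.
\end{proof}

\begin{Lemma}\label{lem:limit}\
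\begin{enumerate}
\item For every $u\in\cK$ there are sign-changing $w_\eps\in\cM(\Omega_\eps)$ such that $P(w_\eps)\to P(u)$ and $\Lambda(w_\eps)=\lambda_*+\eps F_V(u)+o(\eps)$ as $\eps\to0^+$.
\item Let $\eps_n\to0^+$ and let $w_n\in\cM(\Omega_{\eps_n})$ be sign-changing functions with $\limsup\Lambda(w_n)\leq\lambda_*$. Then there is $u\in\cK$ such that, along a subsequence, $P(w_n)\to P(u)$ and $\Lambda(w_n)\geq\lambda_*+\eps_nF_V(u)+o(\eps_n)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1) take the field $X$ of Lemma \ref{lem:field}, normalise $u\circ\Phi_\eps^{-1}$ and apply \eqref{eq:expansion} to $u^+$ and $u^-$.

For (2) put $v_n^{\pm}=w_n^{\pm}/\|w_n^{\pm}\|_p$. Along a subsequence, $v_n^{\pm}\to v^{\pm}$ weakly in $W^{1,p}(\bR^N)$ and strongly in $L^p(\bR^N)$. The limits are nonnegative and vanish outside $\overline B$. Hence $v^{\pm}\in\cM(B)$, $v^+v^-=0$ and $E(v^{\pm})\leq\lambda_*$. By Lemma \ref{lem:min}, $v^+-v^-=P(u)$ for some $u\in\cK$, and $E(v^{\pm})=\lambda_*$. So $E(v_n^{\pm})\to E(v^{\pm})$, and the convergence is strong in $W^{1,p}(\bR^N)$.

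Take the field $X$ of Lemma \ref{lem:field} for this $u$. Then $v_n^{\pm}\circ\Phi_{\eps_n}\to v^{\pm}$ in $W^{1,p}_0(B)$, and \eqref{eq:expansion} yields
\[
R(v_n^{\pm})=R(v_n^{\pm}\circ\Phi_{\eps_n})+\eps_nF_V(u)+o(\eps_n).
\]
By Lemma \ref{lem:min}, the larger of the two numbers $R(v_n^{\pm}\circ\Phi_{\eps_n})$ is at least $\lambda_*$.
\end{proof}

\subsection{Bifurcation from the orbit}
We can now reduce the search for eigenvalues of $\Omega_\eps$ to the study of the function $F_V$ on $\cK$.

\begin{Theorem}\label{thm:split}
Let $\cK_1,-\cK_1,\ldots,\cK_m,-\cK_m$ be pairwise disjoint nonempty compact subsets of $\cK$, and suppose that $F_V>c$ on the complement of their union in $\cK$. Put $c_i=\min_{\cK_i}F_V$. Then for all small $\eps>0$
\begin{enumerate}
\item $\lambda_3(\Omega_\eps)\geq\lambda_*+\eps c$,
\item for every $i$ with $c_i<c$, the domain $\Omega_\eps$ has an eigenvalue $\mu_i(\eps)\geq\lambda_2(\Omega_\eps)$ such that $\mu_i(\eps)=\lambda_*+\eps c_i+o(\eps)$.
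\end{enumerate}
\end{Theorem}

\begin{proof}
By Lemma \ref{lem:field} the compact sets $\pm P(\cK_i)$ are pairwise disjoint. Choose open neighbourhoods $O_i\subset L^p(\bR^N)$ of $P(\cK_i)$ such that the $2m$ sets $\pm O_i$ have pairwise disjoint closures.

Consider $\eps_n\to0^+$ and $w_n\in\cN_{\lambda_*+\eps_nc}(\Omega_{\eps_n})$. The function $u$ given by Lemma \ref{lem:limit}(2) satisfies $F_V(u)\leq c$, so it belongs to one of the sets $\pm\cK_i$. Consequently, for small $\eps$, the set $\cN_{\lambda_*+\eps c}(\Omega_\eps)$ is the disjoint union of the open sets $\pm G_i(\eps)$, where
\[
G_i(\eps)=\{w\in\cN_{\lambda_*+\eps c}(\Omega_\eps)\colon P(w)\in O_i\}.
\]
Lemma \ref{lem:index}(1) gives the first assertion.

Let $c_i<c$. We apply Lemma \ref{lem:limit}(1) to a minimum point of $F_V$ on $\cK_i$. It shows that $G_i(\eps)\neq\emptyset$ and that $\mu_i(\eps)=\inf_{G_i(\eps)}\Lambda$ is at most $\lambda_*+\eps c_i+o(\eps)$. If the functions $w_n$ considered above lie in $G_i(\eps_n)$, then $P(u)\in\overline{O_i}$ and hence $u\in\cK_i$. So Lemma \ref{lem:limit}(2) gives the opposite estimate. Finally, $\mu_i(\eps)$ is an eigenvalue by Lemma \ref{lem:index}(2), and $\mu_i(\eps)\geq\lambda_2(\Omega_\eps)$ by Lemma \ref{lem:min}.
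\end{proof}

\section{Domains close to a ball}

In order to apply Theorem \ref{thm:split} we need information on the fluxes $f_u$, $u\in\cK$.

\subsection{The axis of a second eigenfunction}
We use polarisation, as was done for semilinear problems in \cite{BWW}. The strong comparison principle is needed only near those points of $S$ at which the gradient is nonzero, and there the equation is uniformly elliptic.

\begin{Lemma}\label{lem:reflection}
Let $u\in\cK$, $g=g_u$, and let $x\neq y$ be points of $S$ with $g(x)=g(y)>0$. Denote by $\sigma$ the reflection in $(x-y)^{\perp}$ and by $H$ the open half-space bounded by this hyperplane and containing $x$. Then $g=g\circ\sigma$ on the connected component of $\{g>0\}\cap H$ containing $x$.
\end{Lemma}

\begin{proof}
By Fact \ref{fact:rearr}(1) and Lemma \ref{lem:min}, there are $v\in\cK$ and $a>0$ such that $v^+=a(u^H)^+$. Let $U$ be the intersection of $B$ with a small ball centred at $x$. Both $u$ and $u\circ\sigma$ are positive on $U$. Hence the eigenfunctions $v_1=v$ and $v_2=v\circ\sigma$ satisfy
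\[
v_1=a\max\{u,u\circ\sigma\},\qquad v_2=a\min\{u,u\circ\sigma\}\qquad\text{on }U.
\]
Moreover, $\nabla v_1(x)=\nabla v_2(x)=-ag(x)x\neq0$. After shrinking $U$ we have $v_1,v_2\in C^2(\overline U)$, and $\zeta=v_1-v_2\geq0$ solves
\[
-\diver(A\nabla\zeta)=\lambda_*(v_1^{p-1}-v_2^{p-1})\geq0\qquad\text{in }U
\]
with a uniformly elliptic matrix $A$ of class $C^1$. Since $\zeta(x)=0$ and $\nabla\zeta(x)=0$, the linear strong maximum principle and Hopf lemma give $\zeta=0$ on $U$. Thus $g=g\circ\sigma$ near $x$.

The same reasoning applies to any point of $\{g>0\}\cap H$ at which $g=g\circ\sigma$. So the set of such points is open and closed in $\{g>0\}\cap H$.
\end{proof}

\begin{Theorem}\label{thm:axis}
For every $u\in\cK$ there is $e(u)\in S$ such that $g_u(x)$ is a nondecreasing function of $\langle x,e(u)\rangle$, taking values of both signs. The map $e\colon\cK\to S$ is continuous, odd and $O(N)$-equivariant. The flux $f_u$ determines $e(u)$ up to sign.
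\end{Theorem}

\begin{proof}
Put $g=g_u$. By \eqref{eq:moments} and Fact \ref{fact:Payne}, $g$ has a zero and does not vanish identically. Replacing $u$ by $-u$ if necessary, we may assume that $\max g>0$. On $\{g>0\}$ the function $g$ is of class $C^1$, and we write $\nabla g$ for its tangential gradient. Call $t\in(0,\max g)$ good if $\nabla g\neq0$ at some point of the level $L_t=\{g=t\}$. By the mean value theorem, good values are dense in $(0,\max g)$.

First we show that $\{g>t\}$ is a spherical cap for every good $t$. For distinct $x,y\in L_t$, Lemma \ref{lem:reflection} gives $\nabla g(y)=\sigma\nabla g(x)$. Hence $\nabla g\neq0$ on $L_t$, and
\[
\nabla g(y)-\nabla g(x)=\kappa_{xy}(y-x)
\]
for some $\kappa_{xy}\in\bR$. Three distinct points of $S$ are never collinear. Adding these identities around a triangle, we see that $\kappa_{xy}=\kappa$ does not depend on $x,y$. So $b=\nabla g(x)-\kappa x$ does not depend on $x\in L_t$. It is not parallel to $x$, and $\langle b,x\rangle=-\kappa$.

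Thus $L_t$ lies in a section of $S$ by a hyperplane which is not tangent to $S$. The set $L_t$ separates $S$, while no proper subset of this section does. Therefore $L_t$ is the whole section, and $\{g>t\}$ is one of the two open caps bounded by it.

Next we show that these caps are concentric. Fix a good $t$ and let $e$ be the centre of $\{g>t\}$. For distinct $x,y\in L_t$ the reflection $\sigma$ fixes $e$. It maps the open meridian from $e$ to $-e$ through $x$, which lies in $H$, onto the meridian through $y$. By Lemma \ref{lem:reflection}, $g$ takes the same values on both meridians, from $e$ up to its first zero. Hence there is $s\in[-1,1)$ such that $g$ is a positive function of $\langle x,e\rangle$ on $C=\{x\in S\colon\langle x,e\rangle>s\}$, and $g=0$ on $\partial C$.

For any good $t'$ the cap $\{g>t'\}$ is connected, meets $\{g>t\}\subset C$ and misses $\partial C$. So it lies in $C$, and therefore its centre is $e$. By the density of good values, $g^+$ is a nondecreasing, nonconstant function of $\langle x,e\rangle$.

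Put $b^{\pm}(u)=\int_S(g^{\pm})^p\,x\,dS$. We have proved that $b^+(u)$ is a positive multiple of $e$. By \eqref{eq:moments}, $b^-(u)=-b^+(u)$. In particular $g^-\not\equiv0$, and the above argument, applied to $-u$, shows that $g^-$ is a nondecreasing function of $\langle x,-e\rangle$. This proves the first assertion with
\[
e(u)=\frac{b^+(u)}{|b^+(u)|}.
\]
This formula and the identity $b^+(-u)=b^-(u)$ give the properties of $e$. Finally, the connected components of $\{f_u>0\}$ are two caps centred at $\pm e(u)$.
\end{proof}

\begin{Remark}
Theorem \ref{thm:axis} identifies $\cK$ with the twisted product $O(N)\times_{O(N-1)}e^{-1}(e_0)$, where $e_0\in S$. The sets $\cK_i$ used below are neighbourhoods of finitely many slices of this product.
\end{Remark}

\subsection{Order of vanishing of the flux}
Let $\beta(p)$ be the positive root of the equation
\begin{equation}\label{eq:beta}
3\beta^2=\frac{p^2}{p-1}(\beta+1).
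\end{equation}
The function $3\beta^2/(\beta+1)$ is increasing and equals $4$ at $\beta=2$, while $p^2/(p-1)>4$ for $p\neq2$. Hence $\beta(2)=2$, and $\beta(p)>2$ for $p\neq2$.

The computation in the next proof goes back to the work of Krol' \cite{Krol} on homogeneous $p$-harmonic functions, see also \cite{Aronsson}.

\begin{Lemma}\label{lem:plane}
Let $\beta>0$ and $\kappa\geq0$. Let $v\not\equiv0$ be $p$-harmonic in $\{y\in\bR^2\colon y_2>0\}$ and of class $C^1$ up to the boundary. Suppose that $\partial_1v\geq0$ and
\[
v(y_1,0)=0,\qquad\partial_2v(y_1,0)=\kappa\sgn(y_1)|y_1|^{\beta/p}.
\]
Then $\beta=\beta(p)$.
\end{Lemma}

\begin{proof}
The odd extension of $v$ is a nonconstant $p$-harmonic function on $\bR^2$. By Fact \ref{fact:plane}, $\kappa>0$. Put $\alpha=1+\beta/p$.

For $t>0$ the functions $v$ and $t^{-\alpha}v(t\,\cdot)$ have the same Cauchy data on the line $y_2=0$. Near the point $(1,0)$ they are analytic and the equation is elliptic, so the Cauchy data determine their Taylor series. Both functions are analytic outside a closed discrete set, whose complement is connected. Hence they coincide.

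Thus $v=r^{\alpha}\psi(\theta)$ in polar coordinates. Since critical points are isolated, the origin is the only one. We may therefore write $(\alpha\psi,\psi')=\rho(\cos\vartheta,\sin\vartheta)$ with smooth functions $\rho>0$ and $\vartheta$ of $\theta$. This definition and the equation for $v$ give
\[
(\rho\cos\vartheta)'=\alpha\rho\sin\vartheta,\qquad(\rho^{p-1}\sin\vartheta)'=-\Big(1+\frac{\beta}{p'}\Big)\rho^{p-1}\cos\vartheta.
\]
Eliminating $\rho'/\rho$, we find
\[
-\vartheta'=\frac{(\beta+p')\cos^2\vartheta+(\beta+p)\sin^2\vartheta}{p'\cos^2\vartheta+p\sin^2\vartheta}.
\]
So the zeros of $\psi$ are simple, and the distance between consecutive zeros is
\begin{align*}
\omega&=\int_0^{\pi}\Big(1-\frac{\beta}{(\beta+p')\cos^2\vartheta+(\beta+p)\sin^2\vartheta}\Big)d\vartheta\\
&=\pi\Big(1-\frac{\beta}{\sqrt{(\beta+p)(\beta+p')}}\Big).
\end{align*}

By the boundary conditions, $\psi(0)=\psi(\pi)=0$, $\psi$ is positive just after $0$, and it is negative just before $\pi$. Since $v(\cdot,1)$ is nondecreasing, $\psi$ has exactly one zero in $(0,\pi)$. Hence $\omega=\pi/2$, that is, $(\beta+p)(\beta+p')=4\beta^2$. As $p+p'=pp'=p^2/(p-1)$, this is \eqref{eq:beta}.
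\end{proof}

By Theorem \ref{thm:axis} we can write $f_u(x)=\phi_u(\langle x,e(u)\rangle)$ with $\phi_u\in C([-1,1])$.

\begin{Proposition}\label{prop:degree}
There is $u\in\cK$ with the following property: if $\phi_u$ is a polynomial, then $\beta(p)$ is an even integer and $\deg\phi_u\geq\beta(p)$.
\end{Proposition}

\begin{proof}
Take any $\tilde u\in\cK$ and $e\in S$. The cap symmetrisations $(\tilde u^+)^e$ and $(\tilde u^-)^{-e}$ are positive on disjoint caps of each sphere $|x|=r$. We apply Fact \ref{fact:rearr}(2) and Lemma \ref{lem:min} to their difference. This gives $u\in\cK$ which, on every such sphere, is a nondecreasing function of $\langle x,e\rangle$. In particular $e(u)=e$.

Suppose that $\phi_u$ is a polynomial. Then $g_u$ vanishes on a single parallel $\Pi=\{x\in S\colon\langle x,e\rangle=t_0\}$ with $|t_0|<1$, and changes sign across it. Since $\phi_u\geq0$, the order $\beta$ of its zero at $t_0$ is a positive even integer. It suffices to prove that $\beta=\beta(p)$. There is $\kappa_0>0$ such that
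\begin{equation}\label{eq:asympt}
g_u=\kappa_0\sgn(s)|s|^{\beta/p}(1+o(1))\qquad\text{as }s\to0,
\end{equation}
where $s$ is the signed distance from $\Pi$ in $S$, positive on the side of $e$.

Fix $x_0\in\Pi$. Put $\alpha=1+\beta/p$ and
\[
M(r)=r^{-\alpha}\max\{|u(x)|\colon|x-x_0|\leq r\}.
\]
If $M$ is bounded, let $r_n=1/n$ and $M_n=1$. Otherwise let $r_n$ be a maximum point of $M$ on $[1/n,\infty)$ and let $M_n=M(r_n)$; then $r_n\to0$ and $M_n\to\infty$. In both cases the functions
\[
u_n(y)=\frac{u(x_0+r_ny)}{M_nr_n^{\alpha}}
\]
satisfy $|u_n(y)|\leq C\max\{1,|y|\}^{\alpha}$ with $C$ independent of $n$. They solve \eqref{eq:main} with $\lambda=\lambda_*r_n^p$ in the balls $r_n^{-1}(B-x_0)$, which converge smoothly to a half-space.

By the local $C^{1,\gamma}$-estimates, a subsequence of $u_n$ converges locally in $C^1$, up to the boundary, to a function $v$. It is $p$-harmonic in the half-space and vanishes on its boundary. Choose orthonormal coordinates in which the $y_1$-axis is tangent to the meridian at $x_0$ and points towards $e$, and the $y_2$-axis is the inner normal.

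The function $u$ is invariant under the rotations fixing $e$, and in the limit these become translations in $y_3,\ldots,y_N$. So $v$ depends only on $(y_1,y_2)$. The monotonicity of $u$ along meridians gives $\partial_1v\geq0$. By \eqref{eq:asympt},
\[
\partial_2v(y_1,0)=\kappa\sgn(y_1)|y_1|^{\beta/p},
\]
where $\kappa=\kappa_0$ in the first case and $\kappa=0$ in the second. In the second case $\max_{|y|\leq1}|u_n(y)|=1$, so in both cases $v\not\equiv0$. Lemma \ref{lem:plane} now yields $\beta=\beta(p)$.
\end{proof}

\subsection{Non-variational eigenvalues}
Let $C_\ell$ be the Gegenbauer polynomial of degree $\ell$ associated with $S$ (the Chebyshev polynomial if $N=2$), normalised by $C_\ell(1)=1$. For $u\in\cK$ put
\[
a_\ell(u)=\int_Sf_u(x)\,C_\ell(\langle x,e(u)\rangle)\,dS.
\]
The function $a_\ell$ is continuous and $O(N)$-invariant. By the Funk--Hecke formula, every spherical harmonic $Y$ of degree $\ell$ satisfies
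\begin{equation}\label{eq:FH}
F_Y(u)=-(p-1)\,a_\ell(u)\,Y(e(u)).
\end{equation}
In other words, $F_Y$ is the product of a function on the slice and a function of the axis.

\begin{Proposition}\label{prop:count}
Suppose that $\ell\geq4$ and that $a_\ell$ does not vanish identically on $\cK$. Then there is a polynomial $V$ such that, for all small $\eps>0$, the domain $\Omega_\eps$ has at least $\lfloor\ell/2\rfloor-1$ distinct eigenvalues in $(\lambda_2(\Omega_\eps),\lambda_3(\Omega_\eps))$.
\end{Proposition}

\begin{proof}
Put
\[
Y(x)=\operatorname{Re}(x_1+\sqrt{-1}\,x_2)^{\ell},\qquad e_i=\Big(\cos\frac{i\pi}{\ell},\sin\frac{i\pi}{\ell},0,\ldots,0\Big),\quad i=1,\ldots,\ell.
\]
Then $Y(e_i)=(-1)^i$, and $|Y|<1$ on $S\setminus\{\pm e_1,\ldots,\pm e_\ell\}$. Choose closed caps $U_i$ centred at $e_i$ such that the $2\ell$ caps $\pm U_i$ are pairwise disjoint. Outside their union $|Y|\leq q$ for some $q<1$. Let
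\[
\cK_i=e^{-1}(U_i),\qquad c_i(V)=\min_{\cK_i}F_V,\qquad A=(p-1)\max_{\cK}|a_\ell|>0.
\]
By Theorem \ref{thm:axis} the sets $\pm\cK_i$ are nonempty, compact and pairwise disjoint. By \eqref{eq:FH}, $F_Y\geq-qA$ outside their union.

Take $u\in\cK$ at which $|a_\ell|$ is maximal. For at least $\lfloor\ell/2\rfloor$ indices $i$ the sign of $Y(e_i)$ is that of $a_\ell(u)$. Rotating $u$ so that its axis becomes $e_i$, we see that $c_i(Y)=-A$ for these indices.

Fix $c\in(-A,-qA)$. By \eqref{eq:moments}, $|F_V-F_Y|\leq p\lambda_*\max_S|V-Y|$ on $\cK$. Hence, if $V$ is uniformly close to $Y$, then $F_V>c$ outside the union of the sets $\pm\cK_i$, and $c_i(V)<c$ for at least $\lfloor\ell/2\rfloor$ indices.

It remains to make the numbers $c_i(V)$ distinct. The flux determines the axis up to sign, so the compact sets $\{f_u\colon u\in\cK_i\}\subset C(S)$ are pairwise disjoint. By compactness and the density of polynomials, there is a finite dimensional space $\bV\ni Y$ of polynomial functions on $S$ such that the sets
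\[
T_i=\{V\mapsto F_V(u)\colon u\in\cK_i\}\subset\bV^*
\]
are pairwise disjoint.

The functions $c_i\colon\bV\to\bR$ are concave and Lipschitz. At a point of differentiability of $c_i$, its differential belongs to $T_i$. For $i\neq j$ the differentials of $c_i$ and $c_j$ exist and coincide almost everywhere on $\{c_i=c_j\}$. Hence this set has measure zero, and we can choose $V\in\bV$, arbitrarily close to $Y$, for which the numbers $c_i(V)$ are pairwise distinct.

For this $V$ and small $\eps$, Theorem \ref{thm:split} gives $\lfloor\ell/2\rfloor$ distinct eigenvalues $\mu_i(\eps)$ with
\[
\lambda_2(\Omega_\eps)\leq\mu_i(\eps)<\lambda_*+\eps c\leq\lambda_3(\Omega_\eps).
\]
At most one of them equals $\lambda_2(\Omega_\eps)$.
\end{proof}

Combining Propositions \ref{prop:degree} and \ref{prop:count}, we arrive at the main result.

\begin{Theorem}\label{thm:main}
Let $N\geq2$, $p\in(1,\infty)\setminus\{2\}$ and $k\in\mathbb{N}$. If $k\geq2$, assume in addition that
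\begin{equation}\label{eq:generic}
\frac{p^2}{p-1}\notin\Big\{\frac{12j^2}{2j+1}\colon j=2,3,\ldots\Big\}.
\end{equation}
Then there is a polynomial $V$ such that, for all sufficiently small $\eps>0$, the problem \eqref{eq:main} in the smooth strictly convex domain $\Omega_\eps$ given by \eqref{eq:domain} has eigenvalues $\mu_1,\ldots,\mu_k$ satisfying
\[
\lambda_2(\Omega_\eps)<\mu_1<\ldots<\mu_k<\lambda_3(\Omega_\eps).
\]
\end{Theorem}

\begin{proof}
Let $u$ be given by Proposition \ref{prop:degree}. If $a_\ell(u)=0$ for all $\ell\geq2k+2$, then $\phi_u$ is a polynomial of degree at most $2k+1$. In that case $\beta(p)=2j$ for an integer $j\leq k$, and $j\geq2$ because $p\neq2$. This is impossible for $k=1$. For $k\geq2$ it contradicts \eqref{eq:beta} and \eqref{eq:generic}.

Therefore $a_\ell(u)\neq0$ for some $\ell\geq2k+2$, and Proposition \ref{prop:count} applies. The boundaries $\partial\Omega_\eps$ converge to $S$ in $C^{\infty}$, so $\Omega_\eps$ is strictly convex for small $\eps$.
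\end{proof}

\begin{Corollary}
Let $N\geq2$ and $1<p<\infty$. The sequence $\lambda_k(\Omega)$ exhausts the spectrum of \eqref{eq:main} for every smooth bounded convex domain $\Omega\subset\bR^N$ if and only if $p=2$. The same holds for the sequences of Remark \ref{rem:other}.
\end{Corollary}

\begin{Example}
The exponents excluded by \eqref{eq:generic} accumulate only at $1$ and $\infty$. For $8/7\leq p\leq8$ we have $p^2/(p-1)\leq64/7<48/5$, so \eqref{eq:generic} holds. For each such $p\neq2$, the number of eigenvalues between $\lambda_2(\Omega)$ and $\lambda_3(\Omega)$ is unbounded as $\Omega$ ranges over any $C^{\infty}$-neighbourhood of the ball. For the excluded exponents we have proved the existence of non-variational eigenvalues, but not the unboundedness of their number.
\end{Example}

\end{document}
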